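\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem*{thm*}{Theorem}

\numberwithin{equation}{section}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\title[Isogenies and Greek letter elements]{Isogenies and the non-triviality of
Greek letter elements at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
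We show that the classes killed by the $n$th Greek letter construction are
annihilated by a Hecke operator at $p$. It follows that, at every prime and
every height $n \ge 3$, each Greek letter element
$\alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0}$ with $i_0 > \binom{n}{2}$ is non-zero
in the Adams-Novikov $E_2$-term, and has order at least
$p^{i_0-\binom{n}{2}}$. With a slightly larger constant the same holds in the
stable stems. We also prove, at all primes and heights, that the elements
$\alpha^{(n)}_t$ are non-zero in the $E_2$-term of the $E(n)$-local sphere for
all $t<0$, and that their analogs modulo $(p,v_1)$ are non-zero for all $t$
prime to $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

The basic examples of $v_n$-periodic classes in the Adams-Novikov spectral
sequence
$$ \Ext^{s,t}_{BP_*BP}(BP_*, BP_*) \Rightarrow (\pi_{t-s} S)_{(p)} $$
are the Greek letter elements of Miller, Ravenel, and Wilson \cite{MRW}. To
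define them, write $H^sM = \Ext^{s,*}_{BP_*BP}(BP_*, M)$, let $v_i$ be the
Hazewinkel generators, and put $v_0 = p$ and
$$ I_n = (v_0, \ldots, v_{n-1}), \qquad
N^n = BP_*/(v_0^\infty, \ldots, v_{n-1}^\infty), \qquad M^n = v_n^{-1}N^n. $$
A sequence $(i_0, \ldots, i_n)$ of positive integers is \emph{invariant} if each
$v_h^{i_h}$ is primitive modulo $(v_0^{i_0}, \ldots, v_{h-1}^{i_{h-1}})$. For
such a sequence, the iterated connecting homomorphism
$H^0N^n \to H^nBP_*$ sends
$$ \frac{v_n^{i_n}}{p^{i_0}v_1^{i_1}\cdots v_{n-1}^{i_{n-1}}} \mapsto
\alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0}. $$
One abbreviates $\alpha^{(n)}_{t/1, \ldots, 1}$ to $\alpha^{(n)}_t$.

Behrens \cite{Behrens} showed that for $p \ge 5$ the group $H^0M^2$ is described
by congruences between modular forms, and that the spectrum $Q(\ell)$ detects
the resulting elements $\beta_{i/j,k}$. He asked for an analogous detection
theorem at greater heights. Behind this lies a more basic problem, which is the
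last of three questions on Greek letter elements posed by Behrens and Lawson
\cite[Sec.~0.1]{BehrensLawson}: are these elements non-trivial at all?

For $n \le 2$ the answer is known completely \cite{MRW}, \cite{Shimomura}. It is
not always yes, since $\beta_1 = 0$ when $p = 2$. The proof in \cite{MRW} that
$\gamma_t \ne 0$ at odd primes depends on a full calculation of $H^0M^2$. To
argue in the same way at height $n$, one would have to know the groups
$H^{n-h-1}M^h$ for all $h < n$. This paper gives a method which avoids these
groups entirely. The prime $p$ is arbitrary throughout. Our main theorem is the
following.

\begin{thm}\label{thm:main}
Let $n \ge 3$, and let $(i_0, \ldots, i_n)$ be any invariant sequence with
$i_0 > \binom{n}{2}$. Then the element
$$ \alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0} \in \Ext^{n,*}_{BP_*BP}(BP_*,BP_*) $$
is non-zero, and its order is at least $p^{i_0 - \binom{n}{2}}$. The same is
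true of its image in $\Ext^{n,*}_{E(n)_*E(n)}(E(n)_*, E(n)_*)$.
\end{thm}

The order is at most $p^{i_0}$, so the theorem determines it up to a factor
depending only on $p$ and $n$. There are no exceptional indices. For instance,
if $q = p^{i_0-1}$, the theorem applies to
$(i_0, q, q^2, \ldots, q^{n-1}, sq^n)$ for every $s \ge 1$.

Theorem~\ref{thm:main} comes from a statement about arbitrary elements of
$H^0M^n$. Let
$$ \delta_n : H^0M^n \rightarrow \Ext^{n,*}_{E(n)_*E(n)}(E(n)_*, E(n)_*) $$
be the $E(n)$-local Greek letter map. We say that an element of internal degree
$2k$ has \emph{weight} $k$.

\begin{thm}\label{thm:kernel}
Suppose that $y \in H^0M^n$ has weight $k$, that $I_n^r y = 0$, and that
$$ (p-1)\lvert k \rvert \ge rp^n. $$
Assume that $\delta_n(y) = 0$.
\begin{enumerate}
\item If $k > 0$, then $p^{\binom{n}{2}} y = 0$.
\item If $k < 0$, then $y = 0$.
\end{enumerate}
\end{thm}

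In negative weights nothing is lost, and we obtain the whole family of elements
$\alpha^{(n)}_t = \delta_n(v_n^t/pv_1\cdots v_{n-1})$.

\begin{cor}\label{cor:negative}
For all $n \ge 2$ and all $t < 0$, the element $\alpha^{(n)}_t$ is non-zero in
$\Ext^{n,*}_{E(n)_*E(n)}(E(n)_*, E(n)_*)$.
\end{cor}

For $t > 0$, the element $\alpha^{(n)}_t$ is obtained from $v_n^t$ by applying
$n$ connecting homomorphisms. A variant of our method shows that, for $t$ prime
to $p$, the first $n-2$ of them never kill it.

\begin{thm}\label{thm:V1}
Let $n \ge 3$, and let $t$ be a positive integer prime to $p$. Then the image
of $v_n^t$ under the composite of connecting homomorphisms
$$ H^0(BP_*/I_n) \rightarrow H^1(BP_*/I_{n-1}) \rightarrow \cdots \rightarrow
H^{n-2}(BP_*/(p,v_1)) $$
is non-zero.
\end{thm}

For $p$ odd, the target lies in the Adams-Novikov $E_2$-term of the Smith-Toda
complex $V(1)$.

\begin{rmk}
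The earlier results for $n \ge 4$ that we know of concern the elements
$\alpha^{(n)}_t$, and require $p$ to be large compared with $n$. Tanabe
\cite{Tanabe} proved their non-triviality under restrictions on both $p$ and
$t$. Kato, Shimomura, and Shimomura \cite[Thm.~1.4]{KSS} treat the elements
$\alpha^{(n)}_t$, $t \ne 0$, in the homotopy of the $E(n)$-local sphere when
$n^2 \le 2p-1$, and in that range their statement overlaps with ours.
\end{rmk}

The arguments of Baker \cite{Baker} and Behrens \cite{Behrens} use isogenies of
degree prime to $p$ to recognize \emph{cycles} in the chromatic spectral
sequence. We use isogenies of $p$-power degree to recognize \emph{boundaries}.
Let $F$ be the universal deformation of a formal group of height $n$, and let
$V \cong \FF_p^n$ be its group of $p$-torsion points. If $\delta_n(y) = 0$, then
$y$ is the boundary of a cohomology class defined for all formal groups of
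height less than $n$. Where the height is less than $n$, some of the isogenies
between the quotients $F/W$, for $W \subseteq V$, are isomorphisms of formal
groups. There are enough of these to force a linear relation among the values
$y(F/W)$ (Theorem~\ref{thm:hecke}). When $\lvert k \rvert$ is large, only one
term of this relation is left.

The coefficients of the relation are, in reverse order, those of the Hecke
polynomial in Rezk's formula for the logarithm \cite{RezkLog}. Complexes built
from chains of subgroups of $V$ also occur in the theory of power operations
\cite{Ando}, \cite{RezkIsog}. We do not use the results of that theory.

Elements of large order cannot be killed by Adams-Novikov differentials, and so
Theorem~\ref{thm:main} has a consequence in homotopy.

\begin{thm*}[Theorem~\ref{thm:stems}]
Let $n \ge 3$ and $c = (n-1)(n+3)/2$. Every Greek letter element
$\alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0} \in \pi_*S$ defined by a self-map of a
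generalized Moore spectrum with $i_0 > c$ is essential. Its image in
$\pi_*S_{E(n)}$ has order at least $p^{i_0-c}$.
\end{thm*}

This answers the question of Behrens and Lawson affirmatively whenever
$i_0 > c$. In particular, at every prime, the stable stems contain elements of
arbitrarily large order in each positive chromatic filtration.

Our results do not settle the problem in full. In particular, we do not answer
the following questions.
\begin{enumerate}
\item Is $\alpha^{(n)}_t \in H^nBP_*$ non-zero for every odd $p$, every $n$, and
every $t > 0$?
\item Are the elements of Theorem~\ref{thm:main} detected by the height $n$
spectra $Q_U$ of \cite{BehrensLawson}, as hoped in \cite{Behrens}?
\end{enumerate}

\noindent
{\bf Organization of the paper.}

In Section~\ref{sec:css} we explain how to evaluate cochains of the chromatic
cobar complex on chains of isomorphic formal group laws.

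In Section~\ref{sec:models} we use this to turn a diagram of formal group laws
over a punctured spectrum into a morphism of complexes of sheaves.

In Section~\ref{sec:hecke} we apply this construction to the quotients of the
universal deformation, and obtain the Hecke relation.

In Section~\ref{sec:orders} we prove Theorems~\ref{thm:main} and
\ref{thm:kernel}, and Corollary~\ref{cor:negative}.

In Section~\ref{sec:pseries} we show that, modulo $(p,v_1)$, the $p$-series is
linear in the $v_j$ over the subring of $p$th powers.

In Section~\ref{sec:cartier} we combine this with the Cartier operator to prove
Theorem~\ref{thm:V1}.

In Section~\ref{sec:stems} we pass from the $E_2$-term to the stable stems.

\section{The chromatic cobar complex}\label{sec:css}

Fix integers $0 \le e < n$, and put $d = n-e$. We shall need the cases $e = 0$
and $e = 2$. As in \cite{MRW}, define comodules
$$ N_e^0 = BP_*/I_e, \qquad M_e^h = v_{e+h}^{-1}N_e^h, \qquad
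N_e^{h+1} = M_e^h/N_e^h, $$
and let $\partial: M_e^h \to M_e^{h+1}$ be the evident map. Write
$\Omega^\bullet M$ for the unreduced cobar complex of a comodule $M$.

\begin{defn}
An element $y \in H^0M_e^d$ is a \emph{chromatic boundary} if it is a coboundary
in the total complex of
$$ \Omega^\bullet M_e^0 \rightarrow \Omega^\bullet M_e^1 \rightarrow \cdots
\rightarrow \Omega^\bullet M_e^d. $$
\end{defn}

If $y$ has weight $k$, this means that there are cochains of weight $k$
\begin{equation}\label{eq:cocycle}
c = (c_0, \ldots, c_{d-1}), \qquad c_h \in \Omega^{d-1-h}M_e^h,
\end{equation}
such that $c_0$ is a cocycle, the cobar differential of $c_h$ is
$\pm\partial c_{h-1}$ for $h > 0$, and $\partial c_{d-1} = y$.

\begin{lem}\label{lem:boundary}
$\quad$
\begin{enumerate}
\item If $y \in H^0N_e^d$ maps to zero under the iterated connecting
homomorphism $H^0N_e^d \to H^d(BP_*/I_e)$, then $y$ is a chromatic boundary.
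\item If $y \in H^0M^n$ and $\delta_n(y) = 0$, then $y$ is a chromatic boundary.
\end{enumerate}
\end{lem}

\begin{proof}
The complex $M_e^0 \to \cdots \to M_e^{d-1} \to N_e^d$ is a resolution of
$BP_*/I_e$. Its total cobar complex computes $H^*(BP_*/I_e)$, and in that
complex $y$ represents its own image under the connecting homomorphism, up to
sign. This gives (1).

By Landweber exactness, $M^0 \to \cdots \to M^n$ becomes a resolution of
$E(n)_*$ after tensoring with $E(n)_*$, and $\delta_n$ is the associated
connecting homomorphism. For $h \le n$ the map
$$ H^*M^h \rightarrow \Ext_{E(n)_*E(n)}(E(n)_*, E(n)_* \otimes_{BP_*} M^h) $$
is an isomorphism \cite[Thm.~3.1]{HoveySadofsky}. The two total complexes are
therefore quasi-isomorphic, and (2) follows.
\end{proof}

It will be important that the chromatic resolution depends only on the
stratification by height. Define a \emph{stratified ring} to be a ring $A$
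with radical ideals $J_0 \subseteq \cdots \subseteq J_d$, where $J_0$ is the
nilradical and $J_{h+1}$ is the radical of $J_h + (f_h)$ for some $f_h \in A$.
A morphism is a ring homomorphism $A \to B$ such that $J_h(B)$ is the radical
of $J_h(A)B$. Put
$$ N^0(A) = A, \qquad M^h(A) = N^h(A)[f_h^{-1}], \qquad
N^{h+1}(A) = \coker(N^h(A) \to M^h(A)) $$
for $h < d$. The module $N^h(A)$ is supported on the zero locus of $J_h$, so
$M^h(A)$ does not depend on the choice of $f_h$. These constructions are
functorial, and $M^h(B) = M^h(A) \otimes_A B$ for a morphism $A \to B$.

Let $F$ be a formal group law over a $\ZZ_{(p)}$-algebra $A$. Its
$p$-typicalization defines ideals $I_j(F) \subseteq A$. If $I_e(F) = 0$, we
stratify $A$ by the radicals of the ideals $I_{e+h}(F)$. These depend only on
the height of $F$ at each point of $\Spec A$. The ideals $I_j$ are invariant, so
$\Omega^\bullet(BP_*/I_e)$ is a cosimplicial stratified ring. Applying $M^h(-)$
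to it gives $\Omega^\bullet M_e^h$.

Let $\omega(F) = A \cdot dT$ be the cotangent space of $F$ at the origin.
Suppose that
$$ F_0 \rightarrow F_1 \rightarrow \cdots \rightarrow F_s $$
is a chain of isomorphisms, not necessarily strict, of formal group laws over
$A$ with $I_e(F_i) = 0$. The isomorphisms identify all of the $\omega(F_i)$.
Choose a generator $\theta$ of this module, and rescale each coordinate linearly
so that $dT = \theta$. The isomorphisms are now strict. After
$p$-typicalization they are classified by a map $\Omega^s(BP_*/I_e) \to A$.
Given $z \in \Omega^sM_e^h$ of weight $k$, with $h < d$, we multiply its image
in $M^h(A)$ by $\theta^k$ to obtain
$$ z(F_0, \ldots, F_s) \in M^h(A) \otimes_A \omega(F_0)^k. $$
By homogeneity this is independent of $\theta$. It is natural in $A$, commutes
with $\partial$, and takes the $i$th coface map to the omission of $F_i$.

If $v_n$ maps to a unit of $A$, then an element $y \in H^0M_e^d$ of weight $k$
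has in the same way a value
$$ y(F) \in N^d(A) \otimes_A \omega(F)^k. $$
This value is invariant under isomorphisms of $F$, because $y$ is a cocycle. We
often use $dT^k$ to regard it as an element of $N^d(A)$.

\section{Systems of models}\label{sec:models}

Let $(A, \mf{m})$ be a regular local ring of dimension $d$. Let $F$ be a formal
group law over $A$ such that $I_e(F) = 0$, the ideal $I_n(F)$ is
$\mf{m}$-primary, and $F$ has height $n$ at $\mf{m}$. We work on the \'etale
site of
$$ U = \Spec A - \{\mf{m}\}. $$
Let $\mc{M}^h$ be the quasi-coherent sheaf on $U$ associated to $M^h(A)$. The
elements $v_e, \ldots, v_{n-1}$ form a regular sequence in $A$, and $N^d(A)$ is
supported at $\mf{m}$. Hence there is an exact sequence
$$ 0 \rightarrow \mc{O} \rightarrow \mc{M}^0 \rightarrow \cdots \rightarrow
\mc{M}^{d-1} \rightarrow 0. $$
The sheaf $\mc{M}^h$ is the direct image of a quasi-coherent sheaf on the affine
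open subset of $U$ where $v_{e+h}$ is invertible. It is therefore acyclic, with
global sections $M^h(A)$. Thus every $m \in M^{d-1}(A)$ has a class
$[m] \in H^{d-1}(U, \mc{O})$, and
\begin{equation}\label{eq:localcoh}
[m] = 0 \quad \Longrightarrow \quad \partial m = 0 \in N^d(A).
\end{equation}

\begin{defn}\label{defn:models}
A \emph{system of models} of weight $k$ is a sheaf $P$ of partially ordered
sets on the \'etale site of $U$, together with the following data, compatible
with restriction.
\begin{enumerate}
\item For each $\sigma \in P(X)$, a formal group law $F_\sigma$ over
$\mc{O}(X)$, with $I_e(F_\sigma) = 0$, which has the same height as $F$ at every
point of $X$.
\item For $\sigma \le \tau$, an isomorphism $F_\sigma \to F_\tau$. These are
compatible with composition.
\item For each $\sigma$, an $\mc{O}$-linear map
$\iota_\sigma: \omega(F_\sigma)^k \to \mc{O}$. These are compatible with the
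isomorphisms of (2).
\end{enumerate}
\end{defn}

The maps $\iota_\sigma$ are not required to be invertible.

Let $C_\bullet(P)$ be the sheafified complex of integral chains on the nerve of
$P$. Let $c$ be as in (\ref{eq:cocycle}). The formula
$$ (\sigma_0 \le \cdots \le \sigma_s) \mapsto
\iota_{\sigma_0}\, c_{d-1-s}(F_{\sigma_0}, \ldots, F_{\sigma_s}) $$
defines a map of sheaves $C_s(P) \to \mc{M}^{d-1-s}$ for $s \le d-1$. The
equations satisfied by the $c_h$ say precisely that, after a choice of signs for
$s>0$, these assemble into a map of complexes of abelian sheaves
\begin{equation}\label{eq:cP}
c_P : C_\bullet(P) \rightarrow \mc{M}^\bullet[d-1].
\end{equation}
A global section $\sigma$ of $P$ gives a map $\ZZ \to C_\bullet(P)$. In the
derived category, its composite with $c_P$ is the class
$$ [\iota_\sigma c_{d-1}(F_\sigma)] \in H^{d-1}(U, \mc{O}). $$

\begin{lem}\label{lem:discrete}
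Suppose that every connected component of every geometric stalk of $P$ has a
least element. Then the map $C_\bullet(P) \to \ZZ[\pi_0 P]$ is a
quasi-isomorphism. Consequently, if $\sigma_i$ are global sections of $P$ and
$m_i$ are integers such that $\sum m_i \sigma_i$ vanishes in every stalk of
$\ZZ[\pi_0P]$, then
$$ \sum m_i \, [\iota_{\sigma_i} c_{d-1}(F_{\sigma_i})] = 0. $$
\end{lem}

\begin{proof}
A poset with a least element has contractible nerve, so the map is a
quasi-isomorphism on stalks. The map $\sum m_i\sigma_i : \ZZ \to C_\bullet(P)$
is therefore zero in the derived category, and so is its composite with $c_P$.
\end{proof}

\section{The Hecke relation}\label{sec:hecke}

Our models will be quotients by finite subgroups. We use the following form of
Lubin's theorem \cite{Lubin} (see also \cite{Ando}, \cite{Strickland}).

\begin{thm}[Lubin]\label{thm:Lubin}
Let $R$ be a complete Noetherian local domain of residue characteristic $p$,
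and let $G$ be a formal group law over $R$ whose reduction has finite height.
For a finite subgroup $W \subset G(\mf{m}_R)$, the series
$$ g_W(T) = \prod_{x \in W} (T +_G x) $$
is a homomorphism from $G$ to a unique formal group law $G_W$ over $R$. Every
homomorphism of formal group laws over $R$ which has source $G$ and kills $W$
factors uniquely through $g_W$.
\end{thm}

For $W \subseteq W'$ we obtain a homomorphism $g_{W,W'} : G_W \to G_{W'}$ with
$g_{W'} = g_{W,W'} \circ g_W$. Put $a_W = g_W'(0)$ and
$a_{W,W'} = g'_{W,W'}(0)$. Then
\begin{equation}\label{eq:derivs}
a_W = \prod_{x \in W - \{0\}} x, \qquad
a_{W,W'} = \prod_{x \in W' - W} x = \prod_{0 \ne x \in W'/W} g_W(x).
\end{equation}
Over any $R$-algebra in which $a_{W,W'}$ is a unit, $g_{W,W'}$ is an isomorphism
of formal group laws. The series $g_W$ has a unit coefficient, so it is non-zero
modulo every prime of $R$. Hence $G$ and $G_W$ have the same height at every
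point of $\Spec R$.

For the rest of this section and the next, $e = 0$ and $d = n$. Let $F$ be the
$p$-typical formal group law over the Lubin-Tate ring
$$ E = \mathbb{W}(\bar{\FF}_p)[[u_1, \ldots, u_{n-1}]] $$
given by $v_i \mapsto u_i$ for $0 < i < n$, $v_n \mapsto 1$, and
$v_i \mapsto 0$ for $i > n$. Let $R$ be the $E$-algebra classifying Drinfeld
level $p$ structures on $F$. It is a regular local ring, finite and flat over
$E$ \cite[Prop.~4.3]{Drinfeld}. The roots of $[p]_F$ in $\mf{m}_R$ form a group
$V \cong \FF_p^n$, and $[p]_F$ is a unit multiple of $g_V$. For each subspace
$W \subseteq V$ we have a factorization $[p]_F = \psi_W \circ g_W$, and
$\psi_V : F_V \to F$ is an isomorphism.

For a subspace $W \subseteq V$ of codimension $j$, put
$$ \mu(W) = (-1)^j p^{\binom{j}{2}}. $$
This is the M\"obius function of the lattice of subspaces, and the next lemma
is an instance of Weisner's identity.

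\begin{lem}\label{lem:mobius}
For subspaces $W_0 \subseteq V^0 \subsetneq V$, we have
$$ \sum_{W \cap V^0 = W_0} \mu(W) = 0. $$
\end{lem}

\begin{proof}
Call the sum $s(W_0)$, and let $m \ge 1$ be the codimension of $W_0$ in $V$. By
the Gaussian binomial theorem,
$$ \sum_{W_0 \subseteq W_1 \subseteq V^0} s(W_1) = \sum_{W \supseteq W_0} \mu(W)
= \prod_{i=0}^{m-1}(1-p^i) = 0. $$
The result follows by downward induction on $W_0$.
\end{proof}

\begin{thm}\label{thm:hecke}
Let $y \in H^0M^n$ be a chromatic boundary of weight $k$. Then in $N^n(R)$ we
have
\begin{align*}
\sum_{W \subseteq V} \mu(W)\, a_W^{k}\, y(F_W) & = 0 \qquad \text{if $k \ge 0$,}
\\
\sum_{W \subseteq V} \mu(W)\, a_{W,V}^{-k}\, y(F_W) & = 0 \qquad
\text{if $k \le 0$.}
\end{align*}
\end{thm}

\begin{proof}
We apply Section~\ref{sec:models} with $A = R$. Let $P$ be the constant sheaf on
the set of subspaces of $V$. Declare that $W \le W'$ over $X$ if
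$W \subseteq W'$ and $a_{W,W'}$ is invertible on $X$. Attach to $W$ the formal
group law $F_W$, and to $W \le W'$ the isomorphism $g_{W,W'}$.

Pullback along $g_{W,W'}$ takes $dT$ to $a_{W,W'}\,dT$. If $k \ge 0$, define
$\iota_W(dT^k) = a_W^k$. If $k \le 0$, define $\iota_W(dT^k) = a_{W,V}^{-k}$.
The identities $a_{W'} = a_W a_{W,W'}$ and $a_{W,V} = a_{W,W'}a_{W',V}$ show
that in either case we have a system of models.

Consider a geometric point of $U$ lying over the prime $\mf{p}$, and let
$V^0 = V \cap \mf{p}$. This is a subspace of $V$. It is proper, because $F$ has
height less than $n$ at $\mf{p}$. By (\ref{eq:derivs}), in the stalk of $P$ we
have $W \le W'$ if and only if
$$ W \subseteq W' \quad \text{and} \quad W \cap V^0 = W' \cap V^0. $$
The components of the stalk are thus the sets $\{ W : W \cap V^0 = W_0 \}$, for
$W_0 \subseteq V^0$, and each has the least element $W_0$. By
Lemma~\ref{lem:mobius}, the section $\sum \mu(W) W$ of $\ZZ[\pi_0P]$ vanishes in
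every stalk. Choose $c$ as in (\ref{eq:cocycle}). Lemma~\ref{lem:discrete} gives
$$ \sum_W \mu(W) \, [\iota_W c_{n-1}(F_W)] = 0. $$
Now apply (\ref{eq:localcoh}), and use $\partial c_{n-1} = y$.
\end{proof}

\section{The orders of the Greek letter elements}\label{sec:orders}

We keep the notation of Section~\ref{sec:hecke}.

\begin{lem}\label{lem:nilpotent}
Suppose that $(p-1)m \ge rp^n$.
\begin{enumerate}
\item If $W \ne V$, then $a_{W,V}^m \in I_n(F_W)^r$.
\item If $W \ne 0$, then $a_W^m \in I_n(F_W)^r$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $I = I_n(F_W)$. Modulo $I$, the $p$-series of $F_W$ is a unit multiple of
$T^{p^n}$. So if $z$ is a root of this $p$-series in the maximal ideal of a
finite local $R$-algebra $R'$, then $z^{p^n} \in IR'$. Note also that $[j](z)$
is a unit multiple of $z$ for $0 < j < p$, in any formal group law.

For (1), choose $x \in V - W$. Then $z = g_W(x)$ is a $p$-torsion point of
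$F_W$, and $z^{p-1}$ divides $a_{W,V}$ by (\ref{eq:derivs}).

For (2), choose $0 \ne x \in W$. Since $x^{p-1}$ divides $a_W$, it suffices to
show that $x^{p^n} \in I$. By the Weierstrass preparation theorem,
$$ R' = R[[z]]/(\psi_W(z) - x) $$
is a finite free local $R$-algebra. We have $g_W \circ \psi_W = [p]_{F_W}$, as
one sees after composing with $g_W$ on the right. Hence
$[p]_{F_W}(z) = g_W(x) = 0$, and $z^{p^n} \in IR'$. As $x = \psi_W(z)$ is a
multiple of $z$, faithful flatness gives $x^{p^n} \in IR' \cap R = I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
By Morava's change of rings theorem, evaluation on $F$ embeds the weight $k$
part of $H^0M^n$ in $N^n(E)$. Since $R$ is faithfully flat over $E$, the map
$y \mapsto y(F) \in N^n(R)$ is also injective.

By Lemma~\ref{lem:boundary}, Theorem~\ref{thm:hecke} applies to $y$. The element
$y(F_W)$ is killed by $I_n(F_W)^r$. If $k > 0$, Lemma~\ref{lem:nilpotent}(2)
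shows that all terms of the relation with $W \ne 0$ vanish. What remains is
$$ (-1)^n p^{\binom{n}{2}} y(F) = 0. $$
If $k < 0$, Lemma~\ref{lem:nilpotent}(1) shows that all terms with $W \ne V$
vanish, so $y(F_V) = 0$. As $F_V \cong F$, we get $y(F) = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:negative}]
The element $v_n^t/pv_1\cdots v_{n-1}$ is non-zero and is killed by $I_n$. Its
weight is at most $-(p^n-1)-(p-1) \le -p^n$. Apply Theorem~\ref{thm:kernel}(2)
with $r = 1$.
\end{proof}

To prove Theorem~\ref{thm:main}, we show that the numerical hypothesis of
Theorem~\ref{thm:kernel} is forced by invariance. The following is one half of
Baird's description of the invariant sequences (see \cite[Sec.~7]{MRW}).

\begin{lem}\label{lem:Baird}
Let $(i_0, \ldots, i_n)$ be an invariant sequence with $i_0 \ge 2$, and put
$q = p^{i_0-1}$. Then $q$ divides $i_1, \ldots, i_n$, and $i_{h+1} \ge q\, i_h$
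for $1 \le h < n$.
\end{lem}

\begin{proof}
From $\eta_R(v_1) = v_1 + pt_1$ we get $q \mid i_1$. Suppose inductively that
$q \mid i_h$, so that $i_h \ge 2$, and put $i = i_{h+1}$. Map $BP_*BP$ to
$\ZZ_p[[u]]$ by sending $v_h$ to $u$, sending $v_{h+1}$ and $t_1$ to $1$, and
sending the other polynomial generators to $0$. Since
$$ \eta_R(v_{h+1}) \equiv v_{h+1} + v_ht_1^{p^h} - v_h^pt_1 \mod I_h, $$
the image of $\eta_R(v_{h+1})$ has the form $b(1+z)$, where $b \in \ZZ_p^\times$
and $z$ is a unit multiple of $u$. Invariance gives
$b^i(1+z)^i \equiv 1$ modulo $(p^{i_0}, z^{i_h})$. Thus $p^{i_0}$ divides
$\binom{i}{j}$ for $0 < j < i_h$.

For $m \le \nu_p(i)$, the $p$-adic valuation of $\binom{i}{p^m}$ is
$\nu_p(i)-m$. Taking $m = \nu_p(i)$ shows that $p^{\nu_p(i)} \ge i_h$. Taking
$m$ with $p^m < i_h \le p^{m+1}$ then shows that
$p^{\nu_p(i)} \ge p^{i_0+m} \ge q\,i_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
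The element $y = v_n^{i_n}/p^{i_0}v_1^{i_1}\cdots v_{n-1}^{i_{n-1}}$ has order
$p^{i_0}$, and is killed by $I_n^r$ for $r = i_0 + \cdots + i_{n-1}$. Since
$n \ge 3$, we have $i_0 \ge 4$ and $q \ge 8$. By Lemma~\ref{lem:Baird},
$i_0 \le q \le i_1 \le i_{n-1}/8$, and so
$$ r \le \left(\tfrac{1}{8} + \tfrac{8}{7}\right) i_{n-1} \le 2i_{n-1} \le
\tfrac{1}{4} i_n. $$
The weight $k$ of $y$ therefore satisfies
$$ k \ge i_n(p^n-1) - rp^{n-1} \ge \tfrac{3}{4} i_n p^n \ge rp^n. $$
If $p^m\delta_n(y) = 0$, then Theorem~\ref{thm:kernel}(1), applied to $p^my$,
gives $m + \binom{n}{2} \ge i_0$. Finally, $\delta_n(y)$ is the image of
$\alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0}$.
\end{proof}

\section{The $p$-series modulo $(p,v_1)$}\label{sec:pseries}

Let $B = \ZZ_{(p)}[v_2, v_3, \ldots]$, and let $G$ be the $p$-typical formal
group law over $B$ obtained from the universal one by setting $v_1 = 0$.

\begin{prop}\label{prop:linear}
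Modulo $p$, the following hold.
\begin{enumerate}
\item The form $dT$ is an invariant differential of $G$.
\item Every coefficient of $[p]_G(T)$ has the form
$f^p + \sum_{j \ge 2} v_j f_j^p$, with $f, f_j \in B/p$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varphi$ be the ring endomorphism of $(B\otimes \QQ)[[T]]$ with
$\varphi(v_j) = v_j^p$ and $\varphi(T) = T^p$. By the definition of the
Hazewinkel generators \cite{Hazewinkel}, the logarithm $\lambda$ of $G$
satisfies
\begin{equation}\label{eq:functional}
\lambda = T + p^{-1}\sum_{i \ge 2} v_i \, \varphi^i\lambda.
\end{equation}
The coefficient of $T^{p^m}$ in $\lambda$ therefore has denominator at most
$p^{m/2}$. Hence $\lambda' \equiv 1$ modulo $pB[[T]]$, which is (1).

Put $\pi = [p]_G(T)$, and define $\epsilon \in B[[T]]$ by
$\varphi\pi = \pi^p + p\epsilon$. By induction on $m \ge 1$,
$$ \varphi^m\pi \equiv \pi^{p^m} + p\epsilon^{p^{m-1}} \mod p^2. $$
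For a series $f$, write $\Delta f = f(\pi) - pf$, so that $\Delta\lambda = 0$.
Let $\lambda_m$ be the result of applying $\varphi^m$ to the coefficients of
$\lambda$. Then $\varphi^m\lambda = \lambda_m(T^{p^m})$, and
$p\varphi^m\lambda = \varphi^m(\lambda(\pi)) = \lambda_m(\varphi^m\pi)$. The
first derivative of $\lambda_m$ is congruent to $1$ modulo $p$, its higher
derivatives are divisible by $p$, and $p^i/i!$ is divisible by $p$ for
$i \ge 1$. Taylor's formula therefore gives
\begin{equation}\label{eq:Delta}
\Delta(\varphi^m\lambda) = \lambda_m(\pi^{p^m}) - \lambda_m(\varphi^m\pi)
\equiv -p\epsilon^{p^{m-1}} \mod p^2B[[T]].
\end{equation}

Let $\partial_j = \partial/\partial v_j$. Differentiating
(\ref{eq:functional}), we find
$$ \partial_j\lambda = p^{-1}\varphi^j\lambda + \sum_{i \ge 2} p^{i-1} v_i
v_j^{p^i-1} \varphi^i(\partial_j\lambda). $$
Substituting this equation into itself repeatedly gives a $T$-adically
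convergent expansion
$$ \partial_j\lambda = p^{-1}\varphi^j\lambda + \sum_{m > j} b_m \,
\varphi^m\lambda, \qquad b_m \in B. $$
By (\ref{eq:Delta}), the series $\Delta(\partial_j\lambda)$ is integral, and is
congruent to $-\epsilon^{p^{j-1}}$ modulo $p$. On the other hand,
differentiating $\lambda(\pi) = p\lambda$ gives
$\lambda'(\pi)\,\partial_j\pi + \Delta(\partial_j\lambda) = 0$. Thus
$$ \partial_j\pi \equiv \epsilon^{p^{j-1}} \mod p. $$
Since $j \ge 2$, this is a $p$th power. So if $g \in B/p$ is a coefficient of
$\pi$, then each $\partial_jg$ is a $p$th power. All partial derivatives of
$g - \sum v_j\partial_jg$ then vanish, so that it is a $p$th power as well.
This proves (2).
\end{proof}

\section{The Cartier operator and $V(1)$}\label{sec:cartier}

In this section $e = 2$ and $d = n-2 \ge 1$. Let
$$ A = \FF_p[[u_2, \ldots, u_{n-1}]], $$
and let $F$ be obtained from $G$ by $v_j \mapsto u_j$ for $j < n$,
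$v_n \mapsto 1$, and $v_j \mapsto 0$ for $j > n$. Let $K$ be the fraction field
of $A$, and let $K^s$ be a separable closure.

Let $\mc{K}$ be the sheaf of differential $d$-forms. It is free on
$du = du_2 \wedge \cdots \wedge du_{n-1}$. Recall the Cartier operator
$C: \mc{K} \to \mc{K}$ (see \cite[Sec.~7]{Katz}). It is additive, and for
$0 \le m_j < p$ it is given by
$$ C(f^p u_2^{m_2} \cdots u_{n-1}^{m_{n-1}} du) =
\begin{cases}
f\,du, & m_j = p-1 \text{ for all $j$}, \\
0, & \text{otherwise.}
\end{cases} $$
This formula defines $C$ on every \'etale $A$-algebra and on $K^s$, since the
$u_j$ form a $p$-basis of each. The operator $C$ kills exact forms. Put
$$ \Theta(f) = C(f\,du)/du. $$
Then $\Theta(a^pf) = a\Theta(f)$. For an \'etale $A$-algebra $O$, the subring
$O^p$ of $p$th powers is stratified by the $u_j^p$, and
$M^h(O) = M^h(O^p) \otimes_{O^p} O$. Thus $\Theta$ extends to an additive
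endomorphism of the complex $\mc{M}^\bullet$. It extends in the same way to
$N^d(A)$, and commutes with $\partial$.

\begin{thm}\label{thm:cartier}
If $y \in H^0M_2^d$ is a chromatic boundary of weight $k$, and
$k \not\equiv d \mod p$, then $\Theta(y(F)) = 0$.
\end{thm}

The idea is that, locally on $U$, the formal group law $F$ has models which are
constant in some direction, and that $\Theta$ kills everything built from such
models.

Let $F_0$ be obtained from $F$ by raising its coefficients to the power $p^2$.
Since $I_2(F) = 0$, we have
$$ [p]_F(T) = \Phi(T^{p^2}) $$
for a homomorphism $\Phi: F_0 \to F$ of Weierstrass degree $p^d$, with
$\Phi'(0) = u_2$. By Proposition~\ref{prop:linear}(1), $\Phi'(T) = u_2$. Hence
the Weierstrass polynomial of $\Phi$ is separable. Let $V \subset K^s$ be its
set of roots, and let $R = A[V]$, a complete local domain. The set $V$ is a
subgroup of $F_0(\mf{m}_R)$. It is killed by $[p]_{F_0} = \Phi^{p^2}$, and so
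$V \cong \FF_p^d$.

For a subspace $W \subseteq V$, Theorem~\ref{thm:Lubin} gives a factorization of
$\Phi$ as
$$ F_0 \xrightarrow{g_W} F_W \xrightarrow{\psi_W} F, $$
and $\psi_V$ is an isomorphism. Put $b_W = \psi_W'(0)$. Then
\begin{equation}\label{eq:bW}
b_W = u_2/a_W = (\text{a unit of $R$}) \cdot \prod_{x \in V - W} x.
\end{equation}

\begin{lem}\label{lem:flat}
Suppose that $k \not\equiv d \mod p$. For every hyperplane $H \subset V$ there
is a derivation $D$ of $K^s$ with the following properties.
\begin{enumerate}
\item For $W \subseteq W' \subseteq H$, the coefficients of $F_W$, $g_W$, and
$g_{W,W'}$ are killed by $D$.
\item If $W \subseteq H$ and $Df = 0$, then $\Theta(b_W^{-k}f) = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $w_2 = 1/u_2$, and $w_j = u_j/u_2$ for $2 < j < n$. These elements form a
$p$-basis of $K^s$, and their volume form $dw$ satisfies
$du = \pm w_2^{-d-1}dw$.

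Since $\Phi' = u_2$, the difference $\Phi(T) - u_2T$ is a series in $T^p$. By
Proposition~\ref{prop:linear}(2), there are series $f, f_j \in A[[T]]$ with
$$ \Phi(T) = u_2T + f(T)^p + \sum_{j=2}^{n-1} u_j f_j(T)^p. $$
For $x \in V$, dividing the equation $\Phi(x) = 0$ by $u_2$ gives
\begin{equation}\label{eq:affine}
-x = f_2(x)^p + f(x)^p w_2 + \sum_{j > 2} f_j(x)^p w_j.
\end{equation}
So every $\partial x/\partial w_j$ lies in the field $(K^s)^p$.

Let $x_1, \ldots, x_{d-1}$ be a basis of $H$. By solving $d-1$ homogeneous
linear equations in $d$ unknowns over $(K^s)^p$, we find a non-zero derivation
$$ D = \sum_j \gamma_j \frac{\partial}{\partial w_j}, \qquad
\gamma_j \in (K^s)^p, $$
which kills each $x_i$. It then kills the ring $A^p[x_1, \ldots, x_{d-1}]$. This
ring is finite over $A^p$, so it is a complete local domain. The law $F_0$ is
defined over it, and hence it contains $H$. Applying Theorem~\ref{thm:Lubin}
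over this ring gives (1).

For (2), write $k-d-1 = pm + \rho$ with $0 \le \rho \le p-1$. The hypothesis on
$k$ says that $\rho \ne p-1$. If $Df = 0$, then by (\ref{eq:bW}) and (1),
$$ b_W^{-k} f\,du = f^\flat \, w_2^\rho\,dw, \qquad \text{where }
f^\flat = \pm a_W^k w_2^{pm} f \text{ satisfies } Df^\flat = 0. $$
We claim that $f^\flat w_2^\rho = Dg$ for some $g$. If $\gamma_2 \ne 0$, take
$g = f^\flat w_2^{\rho+1}/((\rho+1)\gamma_2)$. Otherwise, choose $j$ with
$\gamma_j \ne 0$, and take $g = f^\flat w_2^\rho w_j/\gamma_j$. The form
$$ (Dg)\,dw = \sum_j \frac{\partial(\gamma_j g)}{\partial w_j}\,dw $$
is exact, and so it is killed by $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cartier}]
Regard $V$ as a finite \'etale group scheme over $K$. Let $X \to U$ be \'etale,
with $X$ connected and function field $K(X)$, and let $W$ be a subgroup scheme
of $V_{K(X)}$. By the uniqueness in Theorem~\ref{thm:Lubin}, the coefficients of
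$F_W$, $g_W$, and $\psi_W$ lie in $K(X)$. They are integral over $A$, and $X$ is
normal, so they lie in $\mc{O}(X)$. The same applies to the $g_{W,W'}$.

Let $P(X)$ be the set of those $W$ for which $b_W$ is invertible on $X$, ordered
by inclusion. This defines a sheaf $P$. For $W \subseteq W'$ in $P(X)$, the maps
$\psi_W$ and $g_{W,W'}$ are isomorphisms over $X$. Setting
$\iota_W(dT^k) = b_W^{-k}$ makes $P$ a system of models. Let $P' \subset P$ be
the subsheaf consisting of the subgroups $W \ne V$.

We compute the stalks. Embed the strict henselization of $U$ at a geometric
point in $K^s$, and let $K^{sh}$ be its fraction field. Its integral closure in
$K^s$ is a local ring, whose maximal ideal meets $R$ in a prime $\mf{p}$. The
subspace $V^0 = V \cap \mf{p}$ is proper, since $F$ has height less than $n$ on
$U$. By (\ref{eq:bW}), the stalk of $P$ consists of the
$\Gal(K^s/K^{sh})$-stable subspaces which contain $V^0$. This Galois group acts
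trivially on $R/\mf{p}$, hence on $V/V^0$, and so every subspace containing
$V^0$ is stable. The stalks of $P$ and of $P'$ therefore both have the least
element $V^0$. By Lemma~\ref{lem:discrete}, the maps
$$ C_\bullet(P') \rightarrow C_\bullet(P) \rightarrow \ZZ $$
are quasi-isomorphisms.

Choose $c$ as in (\ref{eq:cocycle}). We claim that $\Theta \circ c_P$ is
identically zero on $C_\bullet(P')$. Let $X = \Spec O$ be connected and \'etale
over $U$, embed $O$ in $K^s$, and let $W_0 \subseteq \cdots \subseteq W_s$ be a
chain in $P'(X)$. Choose a hyperplane $H \subset V$ containing $W_s$, take $D$
as in Lemma~\ref{lem:flat}, and put $O^\flat = O \cap \ker D$. We have
$O^p \subseteq O^\flat \subseteq O$, so these three rings have the same spectrum
and compatible stratifications. By Lemma~\ref{lem:flat}(1), the chain of
isomorphisms $F_{W_0} \to \cdots \to F_{W_s}$ is defined over $O^\flat$. Hence,
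with $h = d-1-s$, the element
$\iota_{W_0} c_h(F_{W_0}, \ldots, F_{W_s})$ lies in the image of
$$ M^h(O^p) \otimes_{O^p} b_{W_0}^{-k}\,O^\flat \rightarrow M^h(O). $$
By Lemma~\ref{lem:flat}(2), $\Theta$ vanishes on $b_{W_0}^{-k}O^\flat$, and
therefore on this image. This proves the claim.

It follows that $\Theta \circ c_P$ is zero in the derived category. Composing
with the global section $V$ of $P$ gives
$[\Theta(\iota_V c_{d-1}(F_V))] = 0$. By (\ref{eq:localcoh}), we get
$\Theta(\iota_V\, y(F_V)) = 0$. Since $\psi_V$ is an isomorphism over $A$, we
have $\iota_V\, y(F_V) = y(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:V1}]
The class in question is the image of
$$ y = \frac{v_n^t}{v_2 \cdots v_{n-1}} \in H^0N_2^d $$
under the iterated connecting homomorphism. The weight of $y$ is
$$ k = t(p^n-1) - \sum_{j=2}^{n-1}(p^j-1) \equiv d - t \not\equiv d \mod p. $$
In $N^d(A)$ we have
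$$ \Theta(y(F)) =
\Theta\left( \frac{(u_2\cdots u_{n-1})^{p-1}}{(u_2 \cdots u_{n-1})^p} \right)
= \frac{1}{u_2 \cdots u_{n-1}} \ne 0. $$
By Theorem~\ref{thm:cartier}, $y$ is not a chromatic boundary. The result
follows from Lemma~\ref{lem:boundary}(1).
\end{proof}

\begin{rmk}
Equation (\ref{eq:affine}) says that, over the field of $p$th powers, the
torsion points are affine functions of the projective coordinates $w_j$. This
resembles the period map of Gross and Hopkins \cite{GrossHopkins}. Its proof
uses $v_1 = 0$ in an essential way, which is why Theorem~\ref{thm:V1} stops at
$BP_*/(p,v_1)$.
\end{rmk}

\section{Greek letter elements in the stable stems}\label{sec:stems}

Let $M(i_0)$ be the mod $p^{i_0}$ Moore spectrum. Suppose that for
$1 \le h \le n$ we are given a self-map of $M(i_0, \ldots, i_{h-1})$ which
induces multiplication by $v_h^{i_h}$ on $BP$-homology, and let
$M(i_0, \ldots, i_h)$ be its cofiber. The sequence $(i_0, \ldots, i_n)$ is then
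invariant. By the periodicity theorem \cite{HopkinsSmith}, such data exist for a
cofinal set of sequences. The last self-map may be replaced by any of its
iterates.

Put $M = M(i_0, \ldots, i_{n-1})$ and
$k = i_n(p^n-1) - \sum_{h=1}^{n-1} i_h(p^h-1)$. Including the bottom cell of
$M$, applying the last self-map, and projecting to the top cell gives an element
$$ \alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0} \in \pi_{2k-n}S. $$

\begin{thm}\label{thm:stems}
Let $n \ge 3$ and $c = (n-1)(n+3)/2$, and suppose that $i_0 > c$. For every
choice of self-maps, the image of
$\alpha^{(n)}_{i_n/i_{n-1}, \ldots, i_0}$ in $\pi_*S_{E(n)}$ has order at least
$p^{i_0-c}$, and its image in $\pi_*S_{E(n-1)}$ is zero.
\end{thm}

\begin{proof}
The second assertion holds because $M$ is $E(n-1)$-acyclic. For the first,
consider the spectral sequence
$$ E_2^{s,t} = \Ext^{s,t}_{E(n)_*E(n)}(E(n)_*, E(n)_*) \Rightarrow
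\pi_{t-s}S_{E(n)}. $$
By the geometric boundary theorem \cite[Thm.~2.3.4]{Ravenel}, our element has
filtration at least $n$, and is represented up to sign by the algebraic Greek
letter element $\alpha \in E_2^{n,2k}$. By Theorem~\ref{thm:main}, the order of
$\alpha$ is at least $p^{i_0 - \binom{n}{2}}$. It remains to bound the exponent
of the subgroup of $E_2^{n,2k}$ which is killed by differentials.

The $E_2$-term vanishes for $t$ odd. The possible differentials into
$E^{n,2k}$ are therefore
$$ d_{2j+1} : E_{2j+1}^{n-2j-1,\,2(k-j)} \rightarrow E_{2j+1}^{n,2k}, \qquad
1 \le j \le \frac{n-1}{2}. $$
For an integer $a$ prime to $p$, the map $[a]$ is a natural automorphism of all
formal groups over $\ZZ_{(p)}$-algebras. It therefore acts trivially on their
cohomology. It acts on $\omega^m$ by $a^m$, and so $a^m - 1$ annihilates
$E_2^{s,2m}$. Taking $a = 1+p$ for $p$ odd, and $a = 5$ for $p = 2$, we see that
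$E_2^{s,2m}$ is annihilated by $p^{\nu_p(m)+2}$ when $m \ne 0$.

By Lemma~\ref{lem:Baird}, $p^{i_0-1}$ divides $k$. As $j < p^{i_0-1}$, we have
$\nu_p(k-j) = \nu_p(j)$. The subgroup killed by differentials is thus
annihilated by $p^b$, where
$$ b = \sum_{1 \le j \le (n-1)/2} (\nu_p(j)+2) \le \frac{3(n-1)}{2}. $$
Since $\binom{n}{2} + b \le c$, the class of $\alpha$ in $E_\infty^{n,2k}$ has
order at least $p^{i_0-c}$. The same is then true of any homotopy class which it
detects.
\end{proof}

\end{document}
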